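# Identity Testing of Sums of $k$ Read-Once Algebraic Branching Programs in Time $n^{O(\log k)}$

Claude

*Autonomous unpublished manuscript*

**Abstract**

A read-once algebraic branching program (RO-ABP) is an algebraic branching program in which no variable labels two edges. Jansen, Qiao and Sarma [1] constructed a hitting set of size $n^{O(k+\log n)}$ for sums of $k$ RO-ABPs in $n$ variables. We construct one of size $n^{O(\log k)}$, for every $k\ge 2$ and every field with more than $n$ elements. The summands may read the variables in different, unknown orders. This gives deterministic black-box identity tests that run in

1. quasi-polynomial time for sums of polynomially many RO-ABPs,
2. polynomial time for sums of a constant number of RO-ABPs, and
3. time $n^{O(\log k)}$ for sums of $k$ read-once formulas, where the previous bound was $n^{O(k)}$.

The main step is an explicit set of $(nk)^{O(1)}$ shifts, one of which halves the order of vanishing of the sum at a given point, unless that order is already $O(\log k)$.

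## 1 Introduction

The polynomial identity testing problem (PIT) asks whether a given arithmetic computation yields the zero polynomial. Evaluation at a random point solves it [5, 6], whereas an efficient deterministic solution for general circuits would imply circuit lower bounds [4]. A *hitting set* for a class of polynomials is a set of points on which no nonzero member of the class vanishes entirely. An explicit hitting set gives a deterministic black-box test.

Sums of read-once computations are a basic test case, since cancellation between differently structured summands is hard to control. For sums of $k$ read-once formulas, Shpilka and Volkovich [2] obtained time $n^{O(k)}$ when the formulas are given, and $n^{O(k+\log n)}$ in the black-box setting. Jansen, Qiao and Sarma [1] extended both bounds to the stronger model of RO-ABPs. Minahan and Volkovich [3] later brought the black-box bound for formulas down to $n^{O(k)}$.

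The more general read-once *oblivious* programs have quasi-polynomial hitting sets [7, 8]. For sums of $k$ of them, the exponent in the bound of Gurjar, Korwar, Saxena and Thierauf [9] grows exponentially with $k$. Recent polynomial-size constructions cover small Waring rank and noncommutative programs [10], but do not apply to our model. See [11] for a current account of the area.

None of these bounds for sums beats exhaustive search once $k\ge n$. In that range, Oliveira, Shpilka and Volk [12] handled the special case of polynomial-size multilinear depth-3 circuits, with hitting sets of size $2^{\tilde O(n^{2/3})}$.

### 1.1 Results

A *$\Sigma_k$-RO-ABP-polynomial* is a sum of $k$ polynomials computed by RO-ABPs of any size. Throughout, $n,k\ge2$, logarithms are binary, and field operations have unit cost.

We first need a generator for a single program. The one in [1] would contribute a factor $n^{O(\log n)}$, so we replace it. A *curve* is a tuple $\gamma\in\mathbb F[y]^n$, and its degree is the largest degree of a coordinate.

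**Lemma 1** (Generator Lemma). *There is a constant $c$ such that, if $|\mathbb F|\ge n^c$, one can compute in polynomial time a curve $\gamma$ of degree $n^{O(1)}$ with $f(\gamma)\not\equiv0$ for every nonzero RO-ABP-polynomial $f$ in $n$ variables.*

Our main result is the following.

**Theorem 1.** *Let $|\mathbb F|>n$. Given $n$ and $k$, one can compute deterministically, in time $n^{O(\log k)}$, a hitting set $\mathcal H\subseteq\mathbb F^n$ of size $n^{O(\log k)}$ for the $\Sigma_k$-RO-ABP-polynomials in $n$ variables.*

This improves Theorems 1 and 2 of [1]. The exponent $k+\log n$ becomes $\log k$, and the requirement $|\mathbb F|>kn^4$ becomes $|\mathbb F|>n$. Smaller fields can be handled by querying an extension field. The non-black-box and semi-black-box bounds of [1], which contain a term $n^{O(k)}$, improve as well.

**Theorem 2.** *Let $|\mathbb F|>n$, and let $f$ be a sum of $k$ RO-ABP-polynomials in $n$ variables. Whether $f\equiv 0$ can be decided deterministically in time $n^{O(\log k)}$ from a black box for $f$, or from black boxes for the summands. If programs of size at most $s$ are given instead, the time is $n^{O(\log k)}s^{O(1)}$.*

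Every read-once formula can be converted into an RO-ABP. Hence both theorems apply to sums of $k$ read-once formulas, and in particular to multilinear depth-3 circuits of top fan-in $k$.

We do not obtain size $(nk)^{O(1)}$ for unbounded $k$, which remains the natural goal. Our constants are very large, and we do not treat preprocessed programs.

### 1.2 Techniques for $\Sigma_k$-RO-ABP PIT

As in [1, 2], we look for a shift $v$ such that $f(v+x)$ has a monomial of low degree. The hardness of representation arguments there reach degree $O(k)$ with one shift. We continue with further shifts, each of which halves the degree, until it is $O(\log k)$.

For one halving step, we give weights to the variables and consider the part $h$ of $f(v+x)$ of least weight. If the step fails, the monomials of $h$ shatter a large set. A rank argument then shows that many monomials of $h$ agree outside a set of $O(\log k)$ variables. These monomials all have the same weight, and we can choose weights of size $(nk)^{O(1)}$ that rule this out.

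For Lemma 1, we start with a random generator on so few variables that all choices can be enumerated. We then enlarge the number of variables three times.

Several ingredients come from earlier work. The factorization of derivatives of an RO-ABP is from [1]. Shifting to obtain small monomials was developed further in [13, 14], and weight assignments are standard in PIT [15, 8]. Rank bounds under a random choice of variables go back to Raz [16]; see [17] for sums of read-once formulas. The link between vanishing and shattering is that of Frankl and Pach [18], and our entropy estimate is a form of correlation rounding [19]. Small random hitting sets are due to Heintz and Schnorr [20]. Bootstrapping from few variables appears, by a different mechanism, in [21].

Section 2 fixes notation, and Section 3 proves Lemma 1. Section 4 supplies the first shift. Section 5 contains the rank argument, and Section 6 derives the halving step and the algorithms.

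## 2 Preliminaries

We identify the variable $x_a$ with its index $a\in[n]$. For $S\subseteq[n]$, let $x_S=\prod_{a\in S}x_a$, and let $\partial_S$ denote differentiation by all variables of $S$. The *support* of a multilinear polynomial is the family of sets $S$ for which $x_S$ has a nonzero coefficient. A family *shatters* $U$ if every subset of $U$ equals $S\cap U$ for some member $S$.

For $f\not\equiv0$, let $\operatorname{mult}_v(f)$ be the least degree of a monomial of $f(v+x)$. Let $\mathcal W^n_r$ be the set of vectors in $\{0,1\}^n$ with at most $r$ ones.

**Definition 1.** *An RO-ABP is a directed acyclic multigraph with a designated source and sink. Edges are labeled by field elements or variables, and each variable labels at most one edge. The weight of a path is the product of its labels. The program computes the sum of the weights of all paths from source to sink.*

This includes the layered programs of [1]. We put any unused variable on an isolated edge. For each program we fix a linear order of the variables that every path respects, and call it the *order* of the program. Replacing $x_a$ by $\alpha x_a+\beta$ gives an RO-ABP with the same order.

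Let $f$ be the polynomial computed. Write $f_{a,b}$ for the sum of the weights of all paths from the head of the edge $x_a$ to the tail of the edge $x_b$. We also allow $a=\mathsf s$, for paths starting at the source, and $b=\mathsf t$, for paths ending at the sink. Thus $f=f_{\mathsf s,\mathsf t}$, and $f_{a,b}$ involves only variables strictly between $a$ and $b$ in the order. If $T=\{c_1,\dots,c_l\}$ is listed in that order, cutting paths at the edges of $T$ gives

$$\partial_T f_{a,b}=f_{a,c_1}f_{c_1,c_2}\cdots f_{c_l,b}.\tag{1}$$

Deleting $T$ breaks the order into runs, which we call *$T$-segments*. By (1), $\partial_Tf$ is a product with one factor for each $T$-segment, and each factor involves only the variables of its segment.

Write $a\prec b$ if $f_{a,b}\not\equiv0$. By (1), $f_{a,b}$ depends on exactly the variables of the *interval* $(a,b)=\{c:a\prec c\prec b\}$. In particular, $\prec$ is transitive. The *type* of a program computing a nonzero polynomial is the set $(\mathsf s,\mathsf t)$, partially ordered by $\prec$.

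Until the last step of Section 6, we assume that $|\mathbb F|\ge (nk)^c$ for a sufficiently large constant $c$. Section 3 needs only $|\mathbb F|\ge n^c$.

### 2.1 Zero Patterns and Expander Walks

**Lemma 2** ([22]). *Let $p_1,\dots,p_M$ be polynomials of degree at most $d$ in $e$ variables over any field. As $z$ varies, the set $\{i:p_i(z)=0\}$ takes at most $\binom{Md+e}{e}$ values.*

**Lemma 3** (expander walks, see [23]). *For $0<\delta\le 1/2$, one can efficiently turn $O(\ell+\log(1/\delta))$ random bits into $O(\log(1/\delta))$ strings in $\{0,1\}^\ell$, such that any fixed set of density at least $1/2$ contains one of them with probability at least $1-\delta$.*

## 3 Proof of Generator Lemma 1

We may assume that $n$ is large, since otherwise a curve through all of $\{0,1\}^n$ suffices.

**Definition 2.** *Let $\Pi$ be a poset on a subset of $[n]$. A curve $\gamma$ is good for $\Pi$ if $f(\gamma)\not\equiv0$ for every nonzero $f$ computed by an RO-ABP of type $\Pi$ over any extension of $\mathbb F$.*

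*A $(j,d,\delta)$-sampler is a polynomial-time procedure that turns $O(\log n)$ random bits into a curve of degree at most $d$. For each fixed poset of size at most $j$, the curve must be good with probability at least $1-\delta$.*

We can *merge* $M$ curves of degree at most $d$ by evaluating each at $jd+1$ field elements and interpolating one curve through all the resulting points. The new curve has degree $O(Mjd)$. It is good for a poset of size at most $j$ whenever one of the original curves is. Together with Lemma 3, this proves the following.

**Lemma 4.** *If $j,d,1/\delta\le n^{O(1)}$, then a $(j,d,1/2)$-sampler yields a $(j,O(jd\log(1/\delta)),\delta)$-sampler.*

The construction starts from the next lemma.

**Lemma 5.** *For $2\le j\le(\log\log n)^{O(1)}$, there is a $(j,j^{O(1)},1/2)$-sampler.*

*Proof.* Let $J\in[2j^2,4j^2)$ be a power of two, and fix $V\subseteq\mathbb F$ of size $2J$. Consider RO-ABPs on $J$ variables with a given order. By (1), the value of such a program at a given point is a fixed polynomial of degree at most $J+1$ in the at most $(J+1)^2$ numbers $f_{a,b}(0)$.

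By Lemma 2, the programs of all $J!$ orders have only $2^{J^{O(1)}}$ different zero sets in $V^J$. This bound holds for all extension fields together, since any finitely many embed in a common one. A nonzero multilinear polynomial vanishes on at most half of $V^J$ [5, 6]. Hence $J^{O(1)}$ random points hit all these polynomials with probability at least $3/4$. Let $\gamma'$ be the curve interpolating these points.

Choose $\phi:[n]\to[J]$ from a pairwise independent family, and output $\gamma_a=\gamma'_{\phi(a)}$. The map $\phi$ is injective on a given set of size at most $j$ with probability at least $3/4$. The number of random bits is $O(\log n)+J^{O(1)}=O(\log n)$. □

### 3.1 Smooth Filtrations

A *filtration* is a sequence $[n]=X_0\supseteq X_1\supseteq\dots\supseteq X_Q=\emptyset$. It is *$\Lambda$-smooth* on a set $R$ if

$$|R\cap X_l|\le\Lambda\cdot\max(1,|R\cap X_{l+1}|)\qquad\text{for all }0\le l<Q.$$

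**Lemma 6.** *In each case below, one can efficiently sample from $O(\log n)$ bits a filtration with $\Lambda^Q=j^{O(1)}$ that is $\Lambda$-smooth on any fixed set $R$ of size at most $j$ with probability at least $1-j^{-3}$.*

1. *$\log n\le j\le 2^{O(\sqrt{\log n})}$, with a suitable $\Lambda=\Theta(\log^4j)$.*
2. *$j=n$, with a suitable $\Lambda=2^{\Theta(\sqrt{\log n})}$.*

*Proof.* For a power of two $\rho$, define a random set $W\subseteq[n]$ as follows. Pick a prime $q$ among the first $\rho^2\log n$ primes, rounding this number up to a power of two. Pick a pairwise independent map $g$ from the residues modulo $q$ to $[\rho]$. Put $W=\{a:g(a\bmod q)=1\}$. This uses $O(\log\rho+\log\log n)$ bits.

Each element lies in $W$ with probability $1/\rho$. Two distinct elements are congruent with probability at most $\rho^{-2}$, so their indicators have covariance at most $\rho^{-3}$. By Chebyshev's inequality, every set $R'$ of size at least $\rho^2$ satisfies

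$$\Pr\big[\,|R'\cap W|<|R'|/(2\rho)\,\big]\le 8/\rho.\tag{2}$$

In both cases below, we define $X_Q$ by the same rule as the other sets and then replace it by $\emptyset$. The event that the original $X_Q$ meets $R$ is counted as a failure.

**Case 1.** Let $\tau=\lceil4\log j\rceil$, $\rho\in[\tau^2,2\tau^2)$, $Q=\lceil5\log j/\log\tau\rceil$ and $\Lambda=\rho^2$. Obtain $X_{l+1}$ by intersecting $X_l$ with the union of $\tau$ fresh independent copies of $W$.

The set $X_Q$ meets $R$ with probability at most $j\tau^{-Q}\le j^{-4}$. By (2), smoothness fails at a given step with probability at most $(8/\rho)^\tau\le j^{-4}$. The total failure probability is at most $(Q+1)j^{-4}\le j^{-3}$. The number of bits is $O(\log^2j\cdot\log\log n/\log\log j)=O(\log n)$.

**Case 2.** Let $\ell=\lceil\sqrt{\log n}\rceil$, $\rho=2^\ell$, $Q=5\ell$ and $\Lambda=4^Q\rho^2$. Take independent copies $W_1,\dots,W_{2Q}$, using $O(\log n)$ bits in all. Let $X_l$ consist of the elements lying in at least $l$ of them. Then $X_Q$ meets $R$ with probability at most $n4^Q\rho^{-Q}$.

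For $I\subseteq[2Q]$ with $|I|<Q$, put $R_I=R\cap\bigcap_{i\in I}W_i$. At least $Q$ of the copies are independent of $R_I$. By (2), except with probability $(8/\rho)^Q$, either $|R_I|<\rho^2$ or some $i\notin I$ has $|R_I\cap W_i|\ge|R_I|/(2\rho)$. In either event,

$$|R_I|\le\rho^2\max(1,|R\cap X_{|I|+1}|).$$

Since $R\cap X_l$ is the union of the at most $4^Q$ sets $R_I$ with $|I|=l$, these inequalities give smoothness. As $\rho^Q\ge n^5$, the total failure probability is at most $4^Q(n+8^Q)\rho^{-Q}\le n^{-3}$. □

### 3.2 Increasing the Number of Variables

**Lemma 7.** *Let $j$ and $\Lambda$ be as in Lemma 6. A $(\Lambda,d,j^{-3})$-sampler with $d=\Lambda^{O(1)}$ yields a $(j,j^{O(1)},1/2)$-sampler.*

*Proof.* Sample a curve $\gamma$ and, independently, a filtration. Put $D=3d\Lambda^2$, and define

$$\Gamma^{(l)}_c(y)=\sum_{0\le i<l,\ c\in X_i}\gamma_c\big(y^{D^i}\big).$$

We output $\Gamma^{(Q)}$, which has degree at most $D^Q=j^{O(1)}$.

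Fix a poset $\Pi$ of size at most $j$. After adjoining $\mathsf s$ and $\mathsf t$, it has at most $(j+1)^2$ intervals. With probability at least $1-2(j+1)^2j^{-3}\ge1/2$, both of the following hold for every nonempty interval $R$:

- the filtration is $\Lambda$-smooth on $R$;
- $\gamma$ is good for the subposet $R\cap X_l$, where $l$ is the last index for which this set is nonempty.

Here we used that the first condition gives $|R\cap X_l|\le\Lambda$ for that index. Assume both conditions, and note that every curve is good for the empty poset. Let $f$ be computed by a program of type $\Pi$ over an extension $\mathbb K$.

**Claim 1.** *If $a\prec b$ lie in $\Pi\cup\{\mathsf s,\mathsf t\}$ and $(a,b)\cap X_l=\emptyset$, then $f_{a,b}(\Gamma^{(l)})\not\equiv0$.*

We use induction on $l$. For $l=0$, the polynomial $f_{a,b}$ is a nonzero constant. Assume the claim for $l$, and let $R=(a,b)$ be disjoint from $X_{l+1}$.

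In the program for $f_{a,b}$, replace $x_c$ by $\Gamma^{(l)}_c$ when $c\notin X_l$. When $c\in X_l$, keep the edge $x_c$ and add a parallel edge labeled $\Gamma^{(l)}_c$. The result is an RO-ABP over $\mathbb K(y)$, computing a polynomial $F(y,x)$.

Take $c\prec c'$ in $(R\cap X_l)\cup\{a,b\}$, and choose a maximal chain from $c$ to $c'$ whose inner elements lie in $X_l$. The intervals between consecutive elements of this chain avoid $X_l$. By (1) and the induction hypothesis, the image of $f_{c,c'}$ in the new program has a nonzero derivative with respect to the inner elements. So that image is nonzero. It follows that $F\not\equiv0$ and that the new program has type $R\cap X_l$.

Therefore $F(y,\gamma(z))$ is a nonzero polynomial in $y$ and $z$. By smoothness, its degree in $y$ is at most

$$\sum_{i<l}|R\cap X_i|\,dD^i\le\sum_{i<l}\Lambda^{l-i+1}dD^i\le2d\Lambda^2D^{l-1}<D^l.$$

So it stays nonzero when we substitute $z=y^{D^l}$. The result of this substitution is $f_{a,b}(\Gamma^{(l+1)})$, which proves the claim.

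The lemma is the case $a=\mathsf s$, $b=\mathsf t$, $l=Q$. □

We now prove Lemma 1. Set $j_3=n$. For $i=2,1,0$, let $j_i$ be the value of $\Lambda$ that Lemma 6 gives for $j=j_{i+1}$. Thus

$$j_2=2^{\Theta(\sqrt{\log n})},\qquad j_1=\Theta(\log^2n),\qquad j_0=\Theta((\log\log n)^4).$$

Lemma 5 gives a $(j_0,j_0^{O(1)},1/2)$-sampler. Suppose we have a $(j_i,j_i^{O(1)},1/2)$-sampler. Since $\log j_{i+1}\le j_i$, Lemma 4 reduces its error to $j_{i+1}^{-3}$ while keeping the degree $j_i^{O(1)}$. Lemma 7 then gives a $(j_{i+1},j_{i+1}^{O(1)},1/2)$-sampler.

After three rounds we have an $(n,n^{O(1)},1/2)$-sampler. Merging its outputs over all $n^{O(1)}$ seeds gives the required curve. □

## 4 A First Shift

The next lemma is a simple variant of the alignment argument of [1]. Its bound is quadratic in $k$ rather than linear, which is enough here.

**Lemma 8.** *In time $(nk)^{O(1)}$ one can compute a set $\mathcal A\subseteq\mathbb F^n$ such that every nonzero $\Sigma_k$-RO-ABP-polynomial $f$ has $\operatorname{mult}_v(f)<3k^2$ for some $v\in\mathcal A$.*

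*Proof.* Let $\gamma$ be the curve of Lemma 1, and let $d$ be its degree. Let $\mathcal A$ consist of its values at $k(n+1)^2nd+1$ field elements. Write $f=f_1+\dots+f_k$. The product of all nonzero polynomials $(f_i)_{a,b}$ stays nonzero on $\gamma$. So there is $v\in\mathcal A$ at which none of them vanishes.

Let $x_S$ be a monomial of least degree in $f(v+x)$, and suppose $|S|\ge3k^2\ge k(2k+1)$. Join two elements of $S$ if they are consecutive within $S$ in one of the $k$ orders. This graph has maximum degree at most $2k$, so it has an independent set $P=\{a_1,\dots,a_k\}$.

Put $T=S\setminus P$. Apply $\partial_T$, and set $x_c=v_c$ for all $c\notin S$. This turns $f$ into $\alpha\prod_{a\in P}(x_a-v_a)$ with $\alpha\neq0$.

In the order of $f_i$, the $T$-segment of $a_i$ contains no other element of $P$. By (1), $f_i$ turns into $\ell_i(x_{a_i})$ times a polynomial free of $x_{a_i}$, where $\deg \ell_i\le1$. By the choice of $v$, either $\ell_i\equiv0$ or $\ell_i(v_{a_i})\ne0$. So some linear functional on the span of $1$ and $x_{a_i}$ annihilates $\ell_i$ but not $x_{a_i}-v_{a_i}$.

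Apply these $k$ functionals, each in its own variable. They annihilate every summand but not the sum, a contradiction. □

## 5 A Hardness of Representation Theorem for Initial Forms

From now on, let $m=100\lceil\log k\rceil$, and let $f=f_1+\dots+f_k$ be a nonzero $\Sigma_k$-RO-ABP-polynomial. *Order $i$* means the order of the program for $f_i$.

For $w\in\mathbb N^n$, the weight of $x_S$ is $w(S)=\sum_{a\in S}w_a$. For $v\in\mathbb F^n$, the sum $h$ of the terms of least weight in $f(v+x)$ is called an *initial form* of $f$. If that weight is $\mu$, then

$$y^{-\mu}f(v_1+y^{w_1}x_1,\dots,v_n+y^{w_n}x_n)=h(x)+y\,g(x,y)\tag{3}$$

for a polynomial $g$. The left side is a sum of $k$ RO-ABP-polynomials over $\mathbb F(y)$, with the same $k$ orders.

**Theorem 3.** *There is an absolute integer constant $C$ with the following property. Let $h$ be an initial form of $f$ that is homogeneous of degree $r$. Suppose its support shatters a set $U$ with $|U|\ge\max(r/2,Cm)$. Then there is a set $Y$ of at most $Cm$ variables such that more than $2^{m/4}$ members of the support agree outside $Y$.*

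Fix $h$ and $U$ for the rest of this section. Write $h=\sum_{B\subseteq U}x_Bh_B$, where the $h_B$ are free of the variables in $U$. Each $h_B$ is nonzero, because $U$ is shattered. Let $S_B$ be the union of $B$ and the set of variables in the lexicographically leading monomial of $h_B$. Then $S_B$ belongs to the support, $S_B\cap U=B$, and $|S_B|=r$.

### 5.1 A Rank Bound

Let $P,T\subseteq U$ be disjoint, with $|P|=m$, and let $\zeta_0\subseteq Z\subseteq[n]\setminus U$. The *trace* of a set $A\subseteq P$ on $Z$ is $S_{T\cup A}\cap Z$.

**Definition 3.** *A set $A\subseteq P$ with trace $\zeta$ is $(Z,\zeta_0)$-tame if, in each of the $k$ orders, at most $m/50$ elements of $P$ lie in $T$-segments that meet the symmetric difference $\zeta\triangle\zeta_0$.*

**Lemma 9.** *The $(Z,\zeta_0)$-tame sets have at most $2^{m/4}$ different traces on $Z$.*

*Proof.* Let $\mathcal Z$ be the set of these traces, and let $\mathbb K=\mathbb F(x_c:c\notin U\cup Z)$. View a multilinear polynomial $G$ as a polynomial in the variables of $(U\setminus P)\cup Z$. For $\zeta\in\mathcal Z$, let $G[\zeta]$ be its coefficient of $x_{T\cup\zeta}$. We regard $G[\zeta]$ as a polynomial in the variables of $P$, treating the remaining variables as scalars. We bound the dimension over $\mathbb K$ of the span of $\{h[\zeta]:\zeta\in\mathcal Z\}$ in two ways.

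*Upper bound.* Let $G$ be one of the $k$ summands on the left of (3). By (1), $G[\zeta]$ is a product over the $T$-segments $\sigma$ of its order. The factor for $\sigma$ involves only variables of $\sigma$, and it depends on $\zeta$ only through $\zeta\cap\sigma$.

Let $J$ be the set of elements of $P$ whose segments meet $\zeta\triangle\zeta_0$, so that $|J|\le m/50$. On every segment that meets $P\setminus J$, the sets $\zeta$ and $\zeta_0$ agree. The product of the factors for these segments is therefore determined by $G$ and $J$. The other factors involve no variable of $P\setminus J$. Hence $G[\zeta]$ lies in a $\mathbb K(y)$-space of dimension at most $2^{|J|}$ that depends only on $G$ and $J$.

It follows that the polynomials $(h+yg)[\zeta]$ span a space of dimension at most

$$k\sum_{j\le m/50}\binom mj2^j\le k(100e)^{m/50}\le k2^{m/6}\le2^{m/4}.$$

Setting $y=0$ preserves the vanishing of minors. So the same bound holds for the $h[\zeta]$.

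*Lower bound.* For each $\zeta\in\mathcal Z$, choose a set $A_\zeta\subseteq P$ with trace $\zeta$. Form the square matrix $M$ whose entry $M_{\zeta,\zeta'}$ is the coefficient of $x_{A_\zeta}$ in $h[\zeta']$. Encode row $\zeta$ as the polynomial

$$q_\zeta=\sum_{\zeta'\in\mathcal Z}M_{\zeta,\zeta'}\,x_{\zeta'}.$$

This is a sum of some of the terms of $h_{T\cup A_\zeta}$, and the leading term is among them. So the leading monomial of $q_\zeta$ has $Z$-part $x_\zeta$.

A linear dependence among the rows would give $\sum_\zeta p_\zeta q_\zeta=0$, with polynomials $p_\zeta$ that are free of the variables in $Z$ and not all zero. But the nonzero products $p_\zeta q_\zeta$ have distinct leading monomials, since their $Z$-parts differ. Thus $M$ is nonsingular, and the dimension is $|\mathcal Z|$. □

### 5.2 Separating the Variables in All Orders

Put $\eta=2^{-600}$, $\Delta=602$ and $p=\eta/(800\Delta)$. Choose the following independently:

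- a uniformly random subset $B$ of $U$;
- a uniformly random $m$-element subset $P$ of $U$;
- a set $Z\subseteq[n]\setminus U$ containing each element independently with probability $p$.

Set $T=B\setminus P$ and $A=B\cap P$. Given $(P,T,Z)$, the set $A$ is a uniform subset of $P$.

Call $a\in P$ *alone* in order $i$ if its $T$-segment contains no other element of $P\cup(S_B\cap Z)$. Let $E$ be the event that, in every order, all but at most $m/100$ elements of $P$ are alone.

**Lemma 10.** *If $C$ is large enough, then $\Pr[E]\ge0.9$.*

*Proof.* Let $u=|U|$. The mean of $|S_B\cap Z|$ is at most $pr\le2pu$. So $|S_B\cap Z|\le200pu$ except with probability $0.01$.

Fix an order. The *window* of $a\in U$ consists of $a$ and the $\Delta$ nearest elements of $U$ on each side, or as many as exist. Draw the elements $a_1,\dots,a_m$ of $P$ one at a time. Call $a_j$

- *crowded* if its window meets the window of an earlier element;
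- *exposed* if it is not crowded and one side of its window contains no element of $B$;
- *touched* if an element of $S_B\cap Z$ lies between the two ends of its window.

Suppose $a_j$ is none of these, and its window contains no later element of $P$. Then its window contains an element of $T$ on each side, and $a_j$ is alone. A later element that does lie in this window is crowded. Moreover, the elements that are not crowded have disjoint windows. So the number of elements that are not alone is at most

$$2\cdot\#\text{crowded}+\#\text{exposed}+\#\text{touched}.\tag{4}$$

Condition on $a_1,\dots,a_{j-1}$ and on the restriction of $B$ to their windows. Then $a_j$ is crowded or has a shortened window with probability at most $6\Delta m/(u-m)$. Otherwise it is exposed with probability at most $2^{1-\Delta}=\eta/2$. For large $C$, it is therefore crowded or exposed with probability at most $\eta$.

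Next condition instead on $B$, $Z$ and $a_1,\dots,a_{j-1}$, where $|S_B\cap Z|\le200pu$. An element outside $U$ lies between the ends of at most $2\Delta$ windows. So $a_j$ is touched with probability at most $400\Delta pu/(u-m)\le\eta$.

If each of $m$ successive events has probability at most $\eta$ given the past, then at least $m/300$ of them occur with probability at most $2^m\eta^{m/300}=2^{-m}$. Apply this to both sequences of events, in each of the $k$ orders. Except with probability $0.01+2k2^{-m}<0.1$, the quantity (4) is at most $m/100$ in every order. □

### 5.3 Proof of Theorem 3

We apply Lemma 9 twice. The first application gives a large family in which all but $O(m)$ variables are nearly constant. The second makes those variables exactly constant.

Write $\mathsf H$ for Shannon entropy. For fixed $P$ and $T$, let $\mathbf S=S_{T\cup A}$ with $A\subseteq P$ uniform, and let $\xi_c$ be the indicator of $c\in\mathbf S$. For each fixed $Z$, the chain rule gives

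$$m\ge\mathsf H(\mathbf S\cap Z)=\sum_{c\in Z}\mathsf H\big(\xi_c\mid\mathbf S\cap Z\cap[c-1]\big).$$

Now average over $Z$. The event $c\in Z$ has probability $p$ and is independent of $Z\cap[c-1]$. Since further conditioning cannot increase entropy, the quantity

$$\Phi=\sum_{c\notin U}\mathsf H(\xi_c\mid\mathbf S\cap Z)$$

has mean at most $m/p$. Thus $\Phi\le10m/p$ with probability at least $0.9$ over $(P,T,Z)$. By Lemma 10, with probability at least $0.8$ over $(P,T,Z)$, the event $E$ holds for at least half of the sets $A$. Fix a triple with both properties, and put $\beta=40/p$.

**First application.** Partition the subsets of $P$ into classes according to their trace on $Z$. Every $A$ for which $E$ holds is $(Z,\emptyset)$-tame. By Lemma 9, some collection of at most $2^{m/4}$ classes covers at least half of all subsets. By Markov's inequality, the classes $\mathcal C$ with $\sum_{c\notin U}\mathsf H(\xi_c\mid A\in\mathcal C)>\beta m$ cover at most a quarter. Hence some class $\mathcal C$ satisfies

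$$|\mathcal C|\ge2^{3m/4-2}\qquad\text{and}\qquad\sum_{c\notin U}\mathsf H(\xi_c\mid A\in\mathcal C)\le\beta m.$$

Let $\varepsilon_c\le1/2$ be the frequency in $\mathcal C$ of the less common value of $\xi_c$. Then $\sum_{c\notin U}\varepsilon_c\log(1/\varepsilon_c)\le\beta m$. Set $\theta=2^{-200\beta}$ and $Z'=\{c\notin U:\varepsilon_c\le\theta\}$. We obtain

$$\sum_{c\in Z'}\varepsilon_c\le m/200\qquad\text{and}\qquad\big|[n]\setminus(U\cup Z')\big|\le\beta m/\theta.\tag{5}$$

**Second application.** Let $\zeta_0$ be the set of $c\in Z'$ for which the more common value of $\xi_c$ in $\mathcal C$ is $1$. By (5) and Markov's inequality, at least half of the sets $A\in\mathcal C$ have a trace on $Z'$ that differs from $\zeta_0$ in at most $m/100$ places.

These sets are $(Z',\zeta_0)$-tame. Indeed, $E$ holds for some $A$, so in each order at most $m/100$ elements of $P$ share their segment with another element of $P$. Any $m/100$ segments therefore contain at most $m/50$ elements of $P$.

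By Lemma 9, at least $2^{3m/4-3}/2^{m/4}>2^{m/4}$ of these sets have the same trace on $Z'$. The corresponding members $S_{T\cup A}$ of the support are distinct, and they agree on $Z'$ and on $U\setminus P$. So they agree outside

$$Y=P\cup\big([n]\setminus(U\cup Z')\big).$$

By (5), $|Y|\le(1+\beta/\theta)m$. It remains to take $C\ge1+\beta/\theta$, and large enough for Lemma 10. □

## 6 A Vanishing Theorem and the PIT Algorithms

Let $C$ be the constant of Theorem 3. If $n\le2Cm$, then $\{0,1\}^n$ is a hitting set of the required size. So assume $n>2Cm$.

We first construct weights that are incompatible with the conclusion of Theorem 3. Put $\lambda=(2n)^{4C}$ and $N=3^{Cm}\lambda$. Note that $N=(nk)^{O(1)}$.

**Lemma 11.** *In time $n^{O(m)}$ one can compute $\omega\in\{0,\dots,N-1\}^n$ such that, for every $Y\subseteq[n]$ of size at most $Cm$, at most $2^{m/4}$ subsets of $Y$ have any given $\omega$-weight.*

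*Proof.* It suffices to treat sets $Y$ of size exactly $Cm$. Call $a\in Y$ *dependent in $Y$* if $\omega_a$ is a combination, with coefficients in $\{-1,0,1\}$, of the $\omega_b$ with $b\in Y$ and $b<a$.

We choose $\omega_1,\omega_2,\dots$ in turn. After $j$ choices, let $d_j(Y)$ be the number of elements of $Y\cap[j]$ that are dependent in $Y$, and put

$$\Psi_j=\sum_{|Y|=Cm}\lambda^{d_j(Y)}\,2^{|Y\setminus[j]|}.$$

Initially $\Psi_0\le(2n)^{Cm}$. Suppose $\omega_{j+1}$ is chosen uniformly. If $j+1\in Y$, then $j+1$ is dependent in $Y$ with probability at most $3^{Cm}/N=1/\lambda$. The term of $Y$ is then multiplied in expectation by at most $(1+\lambda\cdot\lambda^{-1})/2=1$. The other terms do not change. By trying all $N$ values, we find one with $\Psi_{j+1}\le\Psi_j$ in time $n^{O(m)}$.

At the end, $\lambda^{d_n(Y)}\le(2n)^{Cm}$, so each $Y$ has at most $m/4$ dependent elements. If two distinct subsets of $Y$ have equal weight, then the largest element of their symmetric difference is dependent. A subset of given weight is thus determined by which dependent elements it contains. □

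**Theorem 4.** *In time $n^{O(\log k)}$ one can compute a set $\mathcal B\subseteq\mathbb F^n$ of size $(nk)^{O(1)}$, containing $0$, with the following property. If $f$ is a nonzero $\Sigma_k$-RO-ABP-polynomial and $r=\operatorname{mult}_v(f)\ge2Cm$, then $\operatorname{mult}_{v+b}(f)\le r/2$ for some $b\in\mathcal B$.*

*Proof.* Take $\omega$ from Lemma 11. Put $w_a=nN+\omega_a$ and $b(y)=(y^{w_1},\dots,y^{w_n})$. Let $\mathcal B$ consist of the values of $b$ at $n(n+1)N$ field elements, one of which is $0$.

Let $h$ be the initial form of $f$ for $v$ and $w$. We have $w(S)=nN|S|+\omega(S)$ and $0\le\omega(S)<nN$. So $h$ is homogeneous of degree $r$, and all its monomials have the same $\omega$-weight.

Let $\mathbf 1$ be the all-ones vector, and let $x_U$ be a monomial of least degree in $h(\mathbf 1+x)$. Setting the variables outside $U$ to $1$ turns $h$ into a nonzero multiple of $\prod_{a\in U}(x_a-1)$. Every subset of $U$ occurs in this product, so the support of $h$ shatters $U$.

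Suppose $|U|>r/2$. Then Theorem 3 gives more than $2^{m/4}$ members of the support that agree outside a set $Y$ of size at most $Cm$. Their intersections with $Y$ are distinct and have equal $\omega$-weight. This contradicts Lemma 11. Hence $|U|\le r/2$.

Replace $x$ by $\mathbf 1+x$ in (3), and take the coefficient of $x_U$. On the right it is nonzero, as one sees by setting $y=0$. On the left it is $y^{w(U)-\mu}(\partial_Uf)(v+b(y))$. So $(\partial_Uf)(v+b(y))$ is a nonzero polynomial in $y$. Its degree is less than $n(n+1)N$, so $(\partial_Uf)(v+b)\ne0$ for some $b\in\mathcal B$. For this $b$ we have $\operatorname{mult}_{v+b}(f)\le|U|\le r/2$. □

**Proof of Theorem 1.** Let $L=\lceil\log\min(n,3k^2)\rceil$. With $\mathcal A$ from Lemma 8 and $\mathcal B$ from Theorem 4, define the sumset

$$\mathcal H=\mathcal A+\underbrace{\mathcal B+\dots+\mathcal B}_{L}+\mathcal W^n_{2Cm}.$$

Let $f$ be a nonzero $\Sigma_k$-RO-ABP-polynomial. By Lemma 8 and multilinearity, it has multiplicity at most $\min(n,3k^2)$ at some point of $\mathcal A$. At most $L$ applications of Theorem 4 lead to a point $v\in\mathcal A+\mathcal B+\dots+\mathcal B$ with $\operatorname{mult}_v(f)<2Cm$.

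Let $x_S$ be a monomial of least degree in $f(v+x)$, and let $\mathbf 1_S\in\mathcal W^n_{2Cm}$ be the indicator vector of $S$. Then $f(v+\mathbf 1_S)$ equals the coefficient of $x_S$, which is nonzero. So $\mathcal H$ is a hitting set.

Both its size and the time to construct it are at most $(nk)^{O(L)}n^{O(m)}$. This is $n^{O(\log k)}$, because

$$\log(nk)\cdot\log\min(n,3k^2)=O(\log n\cdot\log k).$$

It remains to remove the assumption on the field size. The construction needs $q=(nk)^{O(1)}$ distinct field elements. Suppose $n<|\mathbb F|<q$. Carry it out in an extension $\mathbb E$ with $q\le|\mathbb E|<q^2$, which can be found by exhaustive search. Fix a basis $\alpha_1,\dots,\alpha_e$ of $\mathbb E$ over $\mathbb F$.

Write each point of the resulting hitting set as $v=\sum_j\alpha_jv^{(j)}$ with $v^{(j)}\in\mathbb F^n$. Replace it by the $\mathbb F$-span of the $v^{(j)}$, which has at most $|\mathbb E|$ points. If $f(v)\ne0$, then $f(\sum_jy_jv^{(j)})$ is a nonzero polynomial of degree at most $n<|\mathbb F|$. So $f$ is nonzero somewhere on this span. The size and time remain $n^{O(\log k)}$. □

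**Proof of Theorem 2.** Compute $\mathcal H$ and evaluate $f$ at each of its points. One evaluation takes one query to $f$, or $k$ queries to the summands, or time $ks^{O(1)}$ if the programs are given. Declare $f\equiv0$ exactly when all the values are zero. Since $k\le n^{\log k}$, the stated time bounds follow. □

## References

[1] M. Jansen, Y. Qiao, and J. Sarma M.N. Deterministic identity testing of read-once algebraic branching programs. arXiv:0912.2565, 2009. See also ECCC TR10-084.

[2] A. Shpilka and I. Volkovich. Read-once polynomial identity testing. *Computational Complexity*, 24, 2015.

[3] D. Minahan and I. Volkovich. Complete derandomization of identity testing and reconstruction of read-once formulas. ECCC TR16-171, 2016.

[4] V. Kabanets and R. Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. *Computational Complexity*, 13, 2004.

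[5] J. T. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. *J. ACM*, 27, 1980.

[6] R. Zippel. Probabilistic algorithms for sparse polynomials. In *Proc. EUROSAM*, 1979.

[7] M. A. Forbes and A. Shpilka. Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. In *Proc. FOCS*, 2013.

[8] M. Agrawal, R. Gurjar, A. Korwar, and N. Saxena. Hitting-sets for ROABP and sum of set-multilinear circuits. *SIAM J. Comput.*, 44, 2015.

[9] R. Gurjar, A. Korwar, N. Saxena, and T. Thierauf. Deterministic identity testing for sum of read-once oblivious arithmetic branching programs. arXiv:1411.7341, 2014.

[10] S. Bhardwaj, F. Lakhani, P. Mukhopadhyay, R. Saptharishi, P. Shastri, and A. K. Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

[11] N. Kaplan, A. Shpilka, and Y. Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106, 2026.

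[12] R. Oliveira, A. Shpilka, and B. L. Volk. Subexponential size hitting sets for bounded depth multilinear formulas. arXiv:1411.7492, 2014.

[13] M. Agrawal, C. Saha, and N. Saxena. Quasi-polynomial hitting-set for set-depth-$\Delta$ formulas. In *Proc. STOC*, 2013.

[14] M. A. Forbes, R. Saptharishi, and A. Shpilka. Hitting sets for multilinear read-once algebraic branching programs, in any order. In *Proc. STOC*, 2014.

[15] A. R. Klivans and D. A. Spielman. Randomness efficient identity testing of multivariate polynomials. In *Proc. STOC*, 2001.

[16] R. Raz. Multi-linear formulas for permanent and determinant are of super-polynomial size. *J. ACM*, 56, 2009.

[17] P. Ghosal and B. V. Raghavendra Rao. Limitations of sums of bounded-read formulas. arXiv:2010.01385, 2020.

[18] P. Frankl and J. Pach. On the number of sets in a null $t$-design. *European J. Combin.*, 4, 1983.

[19] P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In *Proc. SODA*, 2012.

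[20] J. Heintz and C.-P. Schnorr. Testing polynomials which are easy to compute. In *Proc. STOC*, 1980.

[21] M. Agrawal, S. Ghosh, and N. Saxena. Bootstrapping variables in algebraic circuits. In *Proc. STOC*, 2018.

[22] L. Rónyai, L. Babai, and M. K. Ganapathy. On the number of zero-patterns of a sequence of polynomials. *J. Amer. Math. Soc.*, 14, 2001.

[23] S. Hoory, N. Linial, and A. Wigderson. Expander graphs and their applications. *Bull. Amer. Math. Soc.*, 43, 2006.
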